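\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\fs}{\mathfrak s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Wave maps with bounded critical norm]{Global regularity of wave maps with bounded critical Sobolev norm in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth wave map from $\R^{1+3}$ to a closed Riemannian manifold is global and scatters, provided that its norm in the critical space $\dot H^{3/2}\times\dot H^{1/2}$ remains bounded. No smallness or symmetry is assumed; for large data such a result was known for corotational maps. We use frames obtained by parallel transport across frequency scales, in which the equation becomes a Weyl system with a quadratic skew-adjoint potential. A bilinear estimate replaces the false $L^2_tL^\infty_x$ Strichartz estimate, and a Carleman inequality rules out a minimal counterexample.
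\end{abstract}

\maketitle

\section{Introduction}

We fix a closed Riemannian manifold $N$, isometrically embedded in $\R^m$. Every constant is allowed to depend on this embedding.

Write $\partial=(\partial_t,\nabla)$ and $\Box=\partial^\mu\partial_\mu=\Delta-\partial_t^2$ on Minkowski space $\R^{1+3}$. A \emph{wave map} on a time interval $I$ is a map $u:I\times\R^3\to N$ such that
\begin{equation}\label{wm}
\Box u=\mathrm{II}(u)(\partial^\mu u,\partial_\mu u),
\end{equation}
where $\mathrm{II}$ is the second fundamental form. It is \emph{classical} if it is smooth and, locally uniformly in time, constant outside a compact set. The scaling $u(\lambda t,\lambda x)$ preserves \eqref{wm} and the \emph{critical norm} $\|\partial u(t)\|_{\dot H^{1/2}}$. The conserved energy is supercritical.

Small data are well understood. Tataru \cite{Tat1} treated the critical Besov space. Global regularity for small critical Sobolev norm is due to Tao \cite{TaoI,TaoII} for the sphere, and was extended to other targets in \cite{KR,NSU,SS,Kr,Tat2}. There is also a large data theory in the energy-critical case of two space dimensions; see for instance \cite{ST1,ST2,KS}. In three dimensions large solutions can blow up in a self-similar way \cite{Sh}, and this behaviour is stable \cite{Do,DM}. The critical norm of the explicit self-similar solution diverges near the singularity, but only like $|\log(T-t)|^{1/2}$.

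This leaves the question of whether a singularity can form while the critical norm stays bounded. For the Navier--Stokes equations it cannot \cite{ESS}. For supercritical wave equations with a power nonlinearity, the analogous statement was proved in the defocusing case \cite{KeM2,KV} and in the radial focusing case \cite{DKM,DR}. For wave maps, the best result known to us is that of Dodson and Lawrie \cite{DL}. They treated corotational maps from $\R^{1+3}$ to $S^3$ and $\mathbf H^3$, for which \eqref{wm} reduces to a radial scalar equation with no derivatives in the nonlinearity. We settle the question for general maps into closed targets.

\begin{theorem}\label{main}
For every $M$ there is $C(M)<\infty$ such that each classical wave map $u:I\times\R^3\to N$ with
\[
\sup_{t\in I}\|\partial u(t)\|_{\dot H^{1/2}}\le M
\]
satisfies $\|\partial u\|_{L^4(I\times\R^3)}\le C(M)$. If moreover $I=[0,T)$ is the maximal forward lifespan of $u$, then $T=\infty$, and there is a solution of $\Box\phi=0$ with $\|\partial u(t)-\partial\phi(t)\|_{\dot H^{1/2}}\to0$ as $t\to\infty$.
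\end{theorem}

In particular, $\limsup_{t\to T}\|\partial u(t)\|_{\dot H^{1/2}}=\infty$ at every finite blow-up time $T$. The proof uses compactness and gives no explicit $C(M)$. We do not show that the $\limsup$ is a limit.

The rest of this section describes the argument informally. The derivative $\partial u$ solves a div-curl system for the pulled-back connection, as in \cite{NSU,SS,Kr}. We express it in Tao's frame \cite{TaoI}, which is built by transporting from one Littlewood--Paley regularization of $u$ to the next. Following Sterbenz and Tataru \cite{ST1}, we let the frequency parameter vary continuously, so that the frame is exactly orthogonal for large data. We also use Tao's frequency envelopes \cite{TaoI}. In this frame the system reads
\[
\partial_t\Psi=\sigma\cdot\nabla\Psi+\cA\Psi,\qquad \cA^*=-\cA,
\]
where $\cA$ is schematically $\sum_k(P_ku)(\partial P_{\le k}u)$.

In higher dimensions one would place $\cA$ in $L^1_tL^\infty_x$. Here that is impossible, and we estimate $\iint|\cA||v|^2$ for waves $v$ instead. We work in the spaces $U^2$ and $V^2$ of \cite{KT1,HHK}, which Candy and Herr \cite{CH} applied to wave maps with small Besov data. The failure of the endpoint Strichartz estimate then costs only a factor $\log J$ when time is cut into $J$ pieces. This loss is just small enough for an Osgood-type induction on the frequency. We deduce that a solution which does not concentrate obeys spacetime bounds. This is a three-dimensional counterpart of the main theorem of \cite{ST1}, and like that theorem it uses Wolff's bilinear estimate.

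Next we construct a minimal counterexample, following the scheme of Kenig and Merle \cite{KeM1} (see also \cite{BG,KS}). We need no large data stability theory. Instead we follow the radiation from each concentration point by parallel transport along light cones, much as in the parametrix of \cite{KR2}, and show that it carries a definite amount of critical norm.

It remains to exclude this counterexample. As in Killip and Visan \cite{KV}, an energy flux argument shows that its core moves slower than light. We then show that it is smooth, that its derivative decays almost like $|x|^{-2}$, and that after a Lorentz boost it stays in a fixed cylinder. Such a solution is constant. The proof of this last fact adapts the Carleman method for the absence of embedded eigenvalues \cite{KT2}; see \cite{AS} for related uniqueness theorems for waves.

\section{Littlewood--Paley pieces and bilinear estimates}\label{linear-sec}

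Let $\chi$ be a smooth radial cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$. For real $l$, let $P_{\le l}$ have symbol $\chi(2^{-l}\xi)$, and put $\dot P_l=\partial_lP_{\le l}$. For integer $k$, put $P_k=P_{\le k}-P_{\le k-1}$ and $f_k=P_kf$. We write $\tilde P_k$ for a slightly wider projection. Mixed norms $L^pL^r$ have time as the outer variable.

We use the standard commutator bound
\begin{equation}\label{comm}
\|[P_k,g]f\|_r\lesssim2^{-k}\|\nabla g\|_{r_1}\|f\|_{r_2},\qquad 1/r=1/r_1+1/r_2.
\end{equation}
Also, if $f$ vanishes within distance $\rho\ge2^{-k}$ of a set $G$, then
\begin{equation}\label{pseudo}
\|f_k\|_{L^2(G)}\lesssim(2^k\rho)^{-10}\sum_i2^{-10|i-k|}\|f_i\|_2.
\end{equation}
To see this, write the kernel of $P_k$ as $\Delta^5K$. On $G$ we may replace $K$ by $(1-\chi(2x/\rho))K$, and then apply Plancherel's theorem.

\begin{definition}
Fix $\alpha=0.99$. An \emph{envelope} is a positive sequence $(d_k)_{k\in\mathbf Z}$ with $2^{-4}\le d_{k+1}/d_k\le2^\alpha$. For a nonnegative sequence $b$ we put $\bar b_k=\sum_i2^{-|i-k|/100}b_i$. Real subscripts of sequences are rounded down.
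\end{definition}

A \emph{spinor} is a function with values in $M_2(\mathbf C)\otimes\mathbf C^m$. The Pauli matrices $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ act by left multiplication on the first factor, and $m\times m$ matrices act on the second. The operator $\Gamma=\sigma\cdot\nabla$ is skew-adjoint, and $\Gamma^2=\Delta$. We call $e^{t\Gamma}f$ a \emph{free wave}. It is a sum of two half-waves, and its Fourier modes of velocity $-\omega$ lie in the range of the projection $p(\omega)=\frac12(1+\sigma\cdot\omega)$.

Let $\cU$ and $\cV$ be the spaces $U^2$ and $V^2$ adapted to $e^{t\Gamma}$. Thus $\cU$ is the atomic space whose atoms are piecewise free waves for which the $L^2$ norms of the pieces have square sum $1$. The norm $\|v\|_{\cV}$ is the sum of $\|v\|_{L^\infty L^2}$ and the $2$-variation of $e^{-t\Gamma}v$ in $L^2$. We use the following facts \cite{KT1,HHK}.

\begin{itemize}
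\item[(V1)] $\cU\subset\cV$, and $e^{-t\Gamma}v$ has one-sided limits when $v\in\cV$.
\item[(V2)] If $\|v\|_\cV\le1$, then $v=\sum_{n\ge0}v^{(n)}$, where $v^{(n)}$ is piecewise free with $O(4^n)$ pieces and $\|v^{(n)}\|_{L^\infty L^2}\lesssim2^{-n}$.
\item[(V3)] If $F\in L^1L^2$, the $\cU$ norm of $\int_{t_0}^te^{(t-s)\Gamma}F(s)\,ds$ is at most a constant times $\sup_{\|v\|_\cV\le1}|\int\la F,v\ra\,dt|$.
\end{itemize}
The Strichartz estimates and (V2) give
\begin{equation}\label{str}
\|v_k\|_{L^3L^6}\lesssim2^{2k/3}\|v\|_\cV,\qquad\|v_k\|_{L^4L^4}\lesssim2^{k/2}\|v\|_\cV.
\end{equation}
A scalar function in the $V^2$ space of $e^{\pm it|D|}$ is the trace of a matrix in $\cV$ (apply $p(\pm D/|D|)$). So our bounds for $\cV$ apply to such functions too.

Our substitute for $L^2L^\infty$ is the norm
\[
\|w\|_Y^2=\sup\frac1{1+\log J}\sum_{j=1}^J\big\||w||v_j|\big\|^2_{L^2(I_j\times\R^3)}.
\]
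The supremum is over all $J$, all disjoint intervals $I_1,\dots,I_J\subset I$, and all $\|v_j\|_\cV\le1$. This norm is translation invariant, monotone in $|w|$, and bounded by the $L^2L^\infty$ norm.

\begin{lemma}\label{bilinear}
We have $\|w_k\|_Y\lesssim2^k\|w_k\|_\cU$.
\end{lemma}

\begin{proof}
By scaling and the atomic decomposition, we may take $w$ to be a free wave of frequency about $1$ and norm $1$.

First let $v$ also be a free wave of norm $1$. Then $\||w||v|\|_{L^2L^2}\lesssim1$, by the method of Klainerman and Machedon \cite{KM}. Indeed, after conjugation both factors are half-waves of the same sign. By Cauchy--Schwarz it suffices to bound $\int_{|\xi|\le2}\delta(\tau-|\xi|-|\zeta-\xi|)\,d\xi$. In bipolar coordinates this is $2\pi|\zeta|^{-1}\int r(\tau-r)\,dr$. The integral is over an interval of length at most $\min(2,|\zeta|)$, on which $r\le2$ and $\tau-r\le2+|\zeta|$. So it is bounded.

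Now suppose that $\|v\|_{L^\infty L^2}\le1$, and that on each of $J$ consecutive intervals $\||w||v|\|_{L^2L^2}\lesssim1$ for all such $w$. We claim that on their union
\begin{equation}\label{log}
\||w||v|\|_{L^2L^2}^2\lesssim1+\log J.
\end{equation}
By duality we must bound $\|\int e^{-t\Gamma}\tilde P_0(|v|G)\,dt\|_2^2$ when $\|G\|_{L^2L^2}=1$. Expand the square. Pairs of times in the same interval contribute $O(1)$ by hypothesis. For other pairs, the dispersive estimate bounds the integrand by $g(t)g(s)/|t-s|$, where $g(t)=\|G(t)\|_2$. Split the family of intervals into two halves, and repeat. By Hilbert's inequality, the pairs separated at any one stage contribute $O(1)$ in total. There are $O(\log J)$ stages, which proves \eqref{log}.

By \eqref{log} and (V2), $\||w||v|\|_{L^2L^2}\lesssim\sum_n2^{-n}(1+n)^{1/2}\lesssim1$ whenever $\|v\|_\cV\le1$. A second application of \eqref{log}, to $v=\sum1_{I_j}v_j$, proves the lemma.
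\end{proof}

For a function $f$ on $I\times\R^3$ we define the scale-invariant quantities
\[
c_k(f)=2^{k/2}\|f_k\|_{L^\infty L^2},\quad z_k(f)=2^{-k/6}\|f_k\|_{L^3L^6},\quad y_k(f)=2^{-k/2}\|f_k\|_Y.
\]
We use $c_k$ at a single time as well. By the inequalities of Bernstein and H\"older,
\begin{equation}\label{short}
z_k\lesssim(2^k|I|)^{1/3}c_k,\qquad y_k\lesssim(2^k|I|)^{1/2}c_k.
\end{equation}

\section{The main proposition}\label{main-sec}

We identify $\partial u$ with the spinor $q=\partial_tu+\sigma\cdot\nabla u$, normalizing the matrix norm so that $|q|=|\partial u|$. When no argument is shown, $c_k,z_k,y_k$ refer to $q$. Put
\[
S(I)^2=\sum_k(c_k^2+z_k^2+y_k^2).
\]
Interpolation and the Littlewood--Paley inequality give $\|q\|_{L^4L^4}\lesssim S(I)$.

\begin{definition}
A \emph{solution} is an $N$-valued distributional solution of \eqref{wm} with $q\in L^\infty\dot H^{1/2}$, for which $S$ is finite on compact intervals. Its \emph{norm} is $\sup_t\|q(t)\|_{\dot H^{1/2}}$.
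\end{definition}

By \eqref{short}, the maps in Theorem \ref{main} are solutions. From now on all solutions have norm at most $M$, and constants may depend on $M$. Theorem \ref{main} follows at once from the next two propositions.

\begin{proposition}[Main proposition]\label{main-prop}
For each $M$, the supremum $F(M)$ of $S(I)$ over all solutions of norm at most $M$ is finite.
\end{proposition}

\begin{proposition}\label{continue}
Let $u$ be a classical wave map with $S([0,T))<\infty$. If $T<\infty$, then $u$ extends smoothly past $T$. If $T=\infty$, then $u$ scatters as in Theorem \ref{main}.
\end{proposition}

We record two elementary facts. First, $S$ is subadditive in $I$. Each $q_k$ is continuous in $L^2$, so by \eqref{short} and dominated convergence, $S(I)\lesssim\|q(t)\|_{\dot H^{1/2}}+o(1)$ as $I$ shrinks to $t$. Thus compact intervals can be cut into finitely many pieces with $S\le C_1=C_1(M)$, and continuity arguments are available.

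Second, by \eqref{wm} and Rellich's theorem, the functions $q$ are equicontinuous in time with values in a compact subset of $L^2_{\rm loc}$. So a sequence of solutions with $S$ locally bounded has a subsequence converging in this topology to a solution on the limiting interval. Each $q_k$ converges locally uniformly, and all our norms are lower semicontinuous. Convergence of solutions is always meant in this sense.

A \emph{$\beta$-bubble} is a triple $Z=(t,x,k)$ with $|q_k(t,x)|\ge\beta2^k$. To \emph{rescale at $Z$} is to translate and dilate so that $Z=(0,0,0)$. Two sequences of triples \emph{diverge} if $|k-k'|+2^k(|t-t'|+|x-x'|)\to\infty$.

\begin{proposition}\label{dispersed}
There are $\eta,\Lambda>0$, depending only on $M$, such that if $I$ is compact and $S(I)>\Lambda$, then there is an $\eta$-bubble with $t\in I$ and $2^k|I|\ge\eta$.
\end{proposition}

Suppose that Proposition \ref{main-prop} fails. Put $M_c=\inf\{M:F(M)=\infty\}$, and fix $M=M_c+1$. A \emph{chain} is a family of consecutive compact intervals $J_i$ and $\eta$-bubbles $Z_i=(t_i,x_i,k_i)$ such that
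\[
S(J_i)\le\Lambda+C_1,\qquad t_i\in J_i,\qquad\lambda_i|J_i|\ge\eta,\quad\text{where }\lambda_i=2^{k_i}.
\]
A \emph{critical solution} is a solution of norm at most $M_c$ defined on the union of a chain indexed by $\mathbf Z$. Cutting time into intervals with $\Lambda<S\le\Lambda+C_1$, we obtain from Proposition \ref{dispersed} a sequence to which the following applies.

\begin{proposition}\label{compact}
Let $u^j$ carry chains indexed by $|i|\le n_j$, where $n_j\to\infty$ and $Z_0=(0,0,0)$. Suppose that the norm of $u^j$ is at most $M_c+o(1)$. Then along a subsequence every $J_i$ and $Z_i$ converges, and $u^j$ converges to a critical solution of norm exactly $M_c$. For fixed $\beta>0$ and $i$, the $\beta$-bubbles of these $u^j$ with times in $J_i$ form a bounded set.
\end{proposition}

So it will suffice to prove the following.

\begin{proposition}[Reduced main proposition]\label{reduced}
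There is no critical solution.
\end{proposition}

Section \ref{gauge-sec} constructs the frame. Section \ref{small-sec} proves Propositions \ref{continue} and \ref{dispersed}, Section \ref{local-sec} localizes the small data theory, and Section \ref{cone-sec} proves Proposition \ref{compact}. Sections \ref{core-sec}--\ref{end-sec} prove Proposition \ref{reduced}.

\section{Parallel transport across scales}\label{gauge-sec}

Let $\Pi$ be the projection onto $TN$. Put $R=2\Pi(u)-1$ and $\Omega_\mu=\frac14[R,\partial_\mu R]$. The matrices $\Omega_\mu$ are antisymmetric, and on tangent fields $\partial+\Omega$ is the Levi-Civita connection. Thus $\partial u$ is covariantly divergence-free and curl-free.

Write $R_l=P_{\le l}R$ and $\dot R_l=\dot P_lR$. We have $\partial R\in L^\infty L^3$ and $\Box R=O(|q|^2)$. So by Bernstein's inequality, any derivative of $R_l$ or $\dot R_l$ of order $j$, at most two of them in time, is $O(2^{jl})$. Solve
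\[
\partial_lU_l=B_lU_l,\qquad B_l=-\tfrac14[R_l,\dot R_l],
\]
with $U_{l_0}=1$. Since $B_l$ is antisymmetric, $U_l$ is orthogonal. Differentiating the equation shows inductively that $U_l$ obeys the same derivative bounds as $R_l$. We let $l_0\to-\infty$ along a subsequence, and call any solution with these bounds a \emph{gauge}. Since $\|B_l\|_3\lesssim2^{-l}$, there is a limit $U$ as $l\to+\infty$, with $\|U-U_l\|_3\lesssim2^{-l}$. When solutions converge, so do their gauges along a subsequence.

Put $\Omega^l=\frac14[R_l,\partial R_l]$ and $A^l=U_l^T(\partial U_l+\Omega^lU_l)$. Then
\begin{equation}\label{al}
\begin{split}
a_l:=\partial_lA^l&=U_l^T\big(\partial B_l+\partial_l\Omega^l+[\Omega^l,B_l]\big)U_l\\
&=U_l^T\big(\tfrac12[\dot R_l,\partial R_l]+[\Omega^l,B_l]\big)U_l.
\end{split}
\end{equation}
The terms containing $\partial\dot R_l$ have cancelled. Hence
\begin{equation}\label{abound}
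|a_l|\lesssim|\dot R_l||\partial R_l|,\qquad|\partial_t^i\nabla^ja_l|\lesssim2^{(i+j+1)l}\quad(i\le1).
\end{equation}

\begin{lemma}\label{product}
{\rm(a)} If $\|B\|_{L^\infty L^\infty}+\|\nabla B\|_{L^\infty L^3}\lesssim1$, then
\[
c_k(Bf)\lesssim\sum_i2^{-|i-k|/6}c_i(f),
\]
and the same holds for $z_k$ and $y_k$.

{\rm(b)} At a fixed time, let $w$ be bounded, with $\|\nabla w\|_{\dot H^{1/2}}\lesssim1$. Let $B$ be a smooth function of $w$, or let $w=R$ and $B=U^T$. If $d$ is an envelope and $c_k(\nabla w),c_k(f)\le d_k$ for all $k$, then
\[
c_k(\nabla B)\lesssim d_k,\qquad2^{k/2}\|[P_k,B]f\|_2\lesssim b_kd_k,\quad\text{where }b=\bar c(\nabla w)+\bar c(f).
\]
\end{lemma}

\begin{proof}
(a) Consider $P_k(Bf_i)$. For $i\le k+5$, the $L^\infty$ bound on $B$ suffices for $z$ and $y$. For $c$ and $i<k-5$, place $\tilde P_kB$ in $L^3$ and $f_i$ in $L^6$. For $i>k+5$, only $\tilde P_iB$ contributes. If $K$ is the kernel of $P_k$, then Cauchy--Schwarz gives
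\[
|P_k(Bf_i)|\le(|K|*|\tilde P_iB|^2)^{1/2}(|K|*|f_i|^2)^{1/2}\lesssim2^{k-i}(|K|*|f_i|^2)^{1/2}.
\]
In each of $L^\infty L^2$, $L^3L^6$ and $Y$, the last factor is bounded by the norm of $f_i$.

(b) Regularizing gives $B=B^{l_0}+\int_{l_0}^\infty g_l\,dl$. Here $g_l=\partial_lU_l^T$, or $g_l=G'(P_{\le l}w)\dot P_lw$ if $B=G(w)$. The first term has gradient $O(2^{l_0})$ and drops out as $l_0\to-\infty$. For all $j\ge0$ and $r\ge2$,
\[
\|\nabla^jg_l\|_2\lesssim2^{(j-3/2)l}d_l,\qquad\|\nabla^jg_l\|_r\lesssim2^{(j-3/r)l}b_l.
\]
This gives the first claim. To bound $2^{k/2}\|[P_k,g_l]f\|_2$, we split $f$ into three parts.

(I) $f'=\sum_{i\le l}f_i$. The product $g_lf'$ has $L^{4/3}$ norm $O(2^{-5l/4}b_ld_l)$, and each derivative costs $2^l$. So $P_k(g_lf')$ contributes $2^{5(k-l)/4-10(k-l)_+}b_ld_l$. The term $g_lP_kf'$ vanishes unless $l\ge k-3$, and then contributes $2^{3(k-l)/2}b_kd_l$.

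(II) $f_i$ with $i>l$ and $|i-k|>5$. Only frequencies of $g_l$ of size at least about $2^{\max(i,k)}$ contribute, which gains $2^{-10(\max(i,k)-l)}$. Place $g_l$ in $L^4$ and $f_i$ in $L^2$, and apply Bernstein's inequality.

(III) $f_i$ with $i>l$ and $|i-k|\le5$. By \eqref{comm} this contributes $2^{l-k}b_ld_k$.

Each part sums to $O(b_kd_k)$.
\end{proof}

By (a), $\bar c(\partial R)\lesssim\bar c$, and likewise for $z$ and $y$. Hence $\|a_l\|_r\lesssim2^{(1-3/r)l}\bar c_l^2$ at each time, for $r\ge2$. Also $\|a_l\|_{L^4L^4}\lesssim(\bar c_l+\bar z_l)\bar c_l$. So $A=\int a_l\,dl$ satisfies
\begin{equation}\label{Abound}
\|A(t)\|_3+\sup_x\int\frac{|A(t,x')|}{|x-x'|^2}\,dx'\lesssim\|q(t)\|^2_{\dot H^{1/2}},\qquad\|A\|_{L^4L^4}\lesssim S^2.
\end{equation}
Letting $l\to\infty$ gives $\partial U=UA-\Omega U$. Thus (a) applies to $U$ and $U^T$.

Put $\Psi=U^Tq$. By Lemma \ref{product}, the sequences $\bar c,\bar z,\bar y$ of $\Psi$ and of $q$ are comparable. Moreover, if $c\le d$ for an envelope $d$, then
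\begin{equation}\label{transfer}
c_k(\nabla R)+c_k(\Psi)\lesssim d_k,\qquad2^{k/2}\|\Psi_k-U^Tq_k\|_{L^\infty L^2}\lesssim\bar c_kd_k.
\end{equation}
With $D=\partial+A$, the div-curl system says exactly that $(D_t-\sigma\cdot D)\Psi=0$. That is,
\begin{equation}\label{weyl}
\partial_t\Psi=\Gamma\Psi+\cA\Psi,\qquad\cA=-A_0+\sigma_jA_j.
\end{equation}
Define $\cA^l$ and $\fa_l$ from $A^l$ and $a_l$ in the same way. All of them are skew-adjoint. Since $\Psi\in L^\infty L^3$ and $\cA\Psi\in L^\infty L^{3/2}$, every solution obeys the energy identity
\begin{equation}\label{energy}
\partial_t|q|^2=\operatorname{div}\la\sigma q,q\ra.
\end{equation}

For an integer $n\ge0$, define $E^n_k$ and $e^n_k$ by
\begin{equation}\label{para}
\partial_t\Psi_k=\Gamma\Psi_k+\cA^{k-n}\Psi_k+E^n_k,\qquad e^n_k=2^{7k/6}\|E_k^n\|_{L^{3/2}L^{6/5}}.
\end{equation}
We omit $n$ when it is zero. Skew-adjointness gives, for any $t,t'\in I$,
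\begin{equation}\label{almost}
|c_k(\Psi(t))^2-c_k(\Psi(t'))^2|\le2e^n_kz_k(\Psi).
\end{equation}

\begin{proposition}\label{error}
If $c\le d$ for an envelope $d$, then $e_k^n\lesssim_n\bar z_k^2d_k$.
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{Eform}
E_k^n=\int_{-\infty}^k[P_k,\fa_l]\Psi\,dl+\int_k^\infty P_k(\fa_l\Psi)\,dl+\int_{k-n}^k\fa_l\Psi_k\,dl.
\end{equation}
In \eqref{al}, place $\partial R_l$ in $L^3L^6$, and $\dot R_l$ in $L^\infty L^2$ or $L^3L^6$. This gives
\[
\|\nabla^j\fa_l\|_{L^3L^{3/2}}\lesssim2^{(j-4/3)l}\bar z_ld_l,\qquad\|\nabla^j\fa_l\|_{L^{3/2}L^3}\lesssim2^{(j-2/3)l}\bar z_l^2.
\]
The second bound handles the last term of \eqref{Eform}. For the others, split $\Psi$ as in the previous proof. In case (I) use the first bound and place $\Psi$ in $L^3L^6$. In cases (II) and (III) use the second bound and place $\Psi_i$ in $L^\infty L^2$. The three contributions to $e_k$ are
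\[
2^{\frac76(k-l)-10(k-l)_+}\bar z_l^2d_l,\quad2^{\frac{7k}6-\frac{2l}3-\frac i2-10(\max(i,k)-l)}\bar z_l^2d_i,\quad2^{\frac13(l-k)}\bar z_l^2d_k,
\]
the last only for $l\le k+5$. They are summable because $\frac76>\alpha+\frac1{50}$.
\end{proof}

We measure the potential in \eqref{para} by $\|a\|_{\cK(I)}=\sup_{\|v\|_\cV\le1}\iint_{I\times\R^3}|a||v|^2$. Then $\iint|a||v||v'|\le\|a\|_\cK\|v\|_\cV\|v'\|_\cV$. By \eqref{abound} and Cauchy--Schwarz, for disjoint intervals $I_1,\dots,I_J$,
\begin{equation}\label{kato}
\sum_{j=1}^J\Big\|\int_{k'}^k|a_l|\,dl\Big\|_{\cK(I_j)}\lesssim(1+\log J)\sum_{k'\le l\le k}\bar y_l^2.
\end{equation}

\begin{lemma}\label{duhamel}
Let $H=2+\sum_{l\le k-n}\bar y_l^2$. Then, with constants independent of $n$,
\begin{gather*}
z_k(\Psi)^2+y_k(\Psi)^2\lesssim(H\log H)(c_k(\Psi)+e^n_k)^2,\\
2^{k/2}\|\Psi_k\|_\cV\lesssim(H\log H)(c_k(\Psi)+e^n_k).
\end{gather*}
\end{lemma}

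\begin{proof}
We may assume $I$ is compact. Cut it into intervals on which the bounded function $\cA^{k-n}$ has $\cK$ norm equal to a small constant, except that on the last it may be smaller. By \eqref{kato} there are $O(H\log H)$ of them. On each, apply $\tilde P_k$ to \eqref{para} and use (V3) and \eqref{str}. The potential term is absorbed, since $\|\Psi_k\|_\cV$ is finite a priori. We get $2^{k/2}\|\Psi_k\|_\cU\lesssim c_k(\Psi)+e^n_k$ there. Now use Lemma \ref{bilinear} and add up. The squares of the $L^3L^6$ and $Y$ norms are subadditive in the interval.
\end{proof}

\section{Small and dispersed solutions}\label{small-sec}

\begin{proposition}\label{small}
If $\|q(t_0)\|_{\dot H^{1/2}}\le\eps$ with $\eps$ small, then $S(I)\lesssim\eps$. If also $c(q(t_0))\le d$ for an envelope $d$, then $c_k\lesssim d_k$ and
\begin{equation}\label{nearfree}
2^{k/2}\|U^Tq_k-e^{(t-t_0)\Gamma}\Psi_k(t_0)\|_{L^\infty L^2}\lesssim\eps d_k.
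\end{equation}
\end{proposition}

\begin{proof}
When $\|y\|_{\ell^2}$ is small, (V3) and \eqref{kato} give
\begin{equation}\label{pert}
2^{k/2}\|\Psi_k-e^{(t-t_0)\Gamma}\Psi_k(t_0)\|_\cU\lesssim\|y\|_{\ell^2}^2\,c_k(\Psi(t_0))+e_k.
\end{equation}
By Proposition \ref{error} with the envelope $\bar c$, we get $S\lesssim\eps+S^3$ as long as $S$ is small. Hence $S\lesssim\eps$ by continuity.

For $\gamma>0$, let $L=\sup_kc_k/(d_k+\gamma)$, which is finite. Apply \eqref{pert}, \eqref{transfer} and Proposition \ref{error} with the envelope $L(d+\gamma)$. This gives $L\lesssim1+\eps L$, so $L\lesssim1$. Let $\gamma\to0$. The same three estimates now give \eqref{nearfree}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{continue}]
Let $T<\infty$. By \eqref{short}, $z$ and $y$ are small in $\ell^2$ on some $[t_0,T)$. Also $\bar c_k$ is small for all $k$ above some $k_1$. Choose $d_k=C\min(1,2^{-4k})$ so large that $c(q(t_0))\le d$, and $c_k\le d_k$ for $k\le k_1$. The preceding argument, applied for $k>k_1$, gives $c_k\lesssim d_k$. So $\partial u$ is bounded, and the classical local theory extends $u$.

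Let $T=\infty$. By Lemma \ref{duhamel}, (V1) and dominated convergence, $\Psi(t)-e^{t\Gamma}q_+\to0$ in $\dot H^{1/2}$ for some $q_+$. Conservation of energy gives $c_k\le C2^{k/2}$, so we may normalize the gauge by $U_{-\infty}=1$. Each $q_k$ is Lipschitz and lies in $L^3L^6$, so $\|q_k(t)\|_\infty\to0$. By dominated convergence, $q$, $A$ and $\nabla U$ tend to zero in $L^3$, and $U_l\to1$ uniformly for each $l$. Thus $(U^T-1)q_k\to0$ in $H^1$ for each $k$. By Lemma \ref{product}(a), $\Psi-q\to0$ in $\dot H^{1/2}$.

Write $e^{t\Gamma}q_+=Q_0+\sigma_jQ_j$. The imaginary parts of the $Q_\mu$ solve the wave equation and tend to zero, so they vanish. For real $Q$, the free equation says that $Q=\partial\phi$ with $\Box\phi=0$.
\end{proof}

The next lemma is the only place where we use the null structure. It relies on the theorem of Wolff and Tao \cite{Wo,TaoB}: two half-waves with $L^2$ data, with frequencies in fixed annuli and with separated velocities, have product bounded in $L^r(\R^{1+3})$ for $r>3/2$.

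\begin{lemma}\label{null}
Consider a sequence of solutions with $S$ bounded, such that $\|q_i\|_{L^\infty L^\infty}\to0$ for each $i$. Then $e_0^n\to0$ for each $n$.
\end{lemma}

\begin{proof}
The functions $q$, and hence $\Psi$, tend to zero in $L^2$ on unit balls, uniformly in the ball and in time. So each $\Psi_i$ tends to zero uniformly.

The sums in the proof of Proposition \ref{error} converge uniformly along the sequence. So it suffices to show, for fixed $l$ and $i$, that $\fa_l\Psi_i(\cdot+h)\to0$ in $L^{3/2}L^{6/5}$ uniformly in $h\in\R^3$. Let $\flat$ denote the adjugate of a $2\times2$ matrix, so that $(Q_0+\sigma_jQ_j)^\flat=Q_0-\sigma_jQ_j$. By \eqref{al}, the $2\times2$ blocks of $\fa_l$ are sums of terms $C\,P_{\le l}(B\psi^\flat)$. Here $\psi$ is one of the $m$ components of $\Psi$, the scalar $C$ is $O(|\dot R_l|)$, and the scalar $B$ is as in Lemma \ref{product}(a).

By that lemma we may replace $\psi$ by finitely many of its pieces $\psi_{i'}$, with an arbitrarily small error. Since $C$ is bounded in $L^3L^6$, it remains to show that
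\[
G=\psi_{i'}^\flat\,\psi'_i(\cdot+h)\to0\quad\text{in }L^3L^{3/2}
\]
for any two components $\psi,\psi'$. As $G$ is bounded in $L^\infty L^1$, convergence in $L^2L^2$ is enough.

Let $\delta>0$. By Lemma \ref{duhamel} and (V2), each factor of $G$ is within $\delta$ in $L^4L^4$ of a piecewise free wave with $O_\delta(1)$ pieces. Decompose these free waves according to velocity, into caps of size $\delta'$. Since $p(\omega)^\flat p(\omega)=0$, neighbouring caps contribute $O_\delta(\delta')$ in $L^2L^2$, by \eqref{str} and Cauchy--Schwarz. The other pairs of caps are bounded in $L^{7/4}L^{7/4}$ by the Wolff--Tao theorem.

Taking $\delta'$ small, we find $G=G_1+G_2$ with spacetime norms $\|G_1\|_{7/4}\le C_\delta$ and $\|G_2\|_2\lesssim\delta$. Hence $\|G\|_2^2\lesssim C_\delta\|G\|_{7/3}+\delta$. Finally $\|G\|_{7/3}\to0$, because $G$ is bounded in $L^2$ and tends to zero uniformly.
\end{proof}

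\begin{proof}[Proof of Proposition \ref{dispersed}]
The absence of the stated bubbles passes to subintervals. So it suffices to prove the following. If $S(I)\le\Lambda_1$, if $\eta$ is small depending on $\Lambda_1$, and if there is no such bubble, then $S(I)\le\Lambda$ with $\Lambda$ independent of $\Lambda_1$. One then takes $\Lambda_1=\Lambda+C_1$.

Choose $n$ with $2^{-n/100}\Lambda_1^2\le1$. We claim that $\sup_ke^n_k\to0$ as $\eta\to0$. Otherwise take a sequence of counterexamples, rescaled so that $k=0$. If $|I|\to0$, then $\bar z_0\to0$ by \eqref{short}, contradicting Proposition \ref{error}. If $|I|$ is bounded below, we contradict Lemma \ref{null}.

Since $\sum_ke_k^n\lesssim_n\Lambda_1^3$, we can therefore make $\|e^n\|_{\ell^2}\le1/(1+\Lambda_1)$. By \eqref{almost}, the numbers $b_k=(c_k(\Psi)+e^n_k)^2$ have sum $O(1)$. Put
\[
G_k=3+\sum_{i<k}\big(z_i(\Psi)^2+y_i(\Psi)^2\big).
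\]
By the choice of $n$, the quantity $H$ in Lemma \ref{duhamel} is $O(G_k)$. Thus $G_{k+1}\le G_k(1+Cb_k\log G_k)$, and so
\[
\log G_{k+1}\le(1+Cb_k)\log G_k.
\]
Since $G_{-\infty}=3$, we get $G_\infty\lesssim1$, independently of $\Lambda_1$.
\end{proof}

\section{Localization}\label{local-sec}

We measure a solution outside the ball $B(x_0,K)$ by
\[
c_k(t;x_0,K)=2^{k/2}\big\|\la2^k(K-|x-x_0|)_+\ra^{-10}q_k(t)\big\|_2,
\]
and we let $\mathcal T(t;x_0,K)$ be the $\ell^2$ norm of this sequence. The weight varies slowly at scale $2^{-k}$, so Bernstein's inequalities hold with it. It is comparable to $1$ when $2^kK\lesssim1$.

\begin{proposition}\label{fill}
Let $v$ be a solution with $\mathcal T(t_0;x_0,\rho)\le\eps$, where $\eps$ is small. Then there is a global solution $\tilde u$ of norm $O(\eps)$ which agrees with $v$ for $|x-x_0|>\rho+|t-t_0|$. If $c_k(t_0;x_0,\rho)\le d_k$ for an envelope $d$, then $c_k(\partial\tilde u)\lesssim d_k$.
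\end{proposition}

\begin{proof}
Take $t_0=0$ and $x_0=0$.

\emph{The data.} Choose $j_0$ with $2\le2^{j_0}\rho<4$. Let $\chi_j$ be smooth at scale $2^{-j}$, equal to $1$ for $|x|\ge\rho-2^{-j-1}$ and to $0$ for $|x|\le\rho-2^{-j}$. Apply the operator $P_{\le j_0}+\sum_{j>j_0}\chi_jP_j$ to $v(0)$ and to $\partial_tv(0)$, and call the results $w_0$ and $w_1$. Nothing changes for $|x|\ge\rho$.

We claim that $\|P_k(\chi_jf_j)\|_2$ is at most $C\min(2^{-10(k-j)},2^{(k-j)/2})$ times the weighted $L^2$ norm of $f_j$. For $k\ge j$ this follows by differentiating. For $k<j$, write $f_j=2^{-j}\operatorname{div}g$ and integrate by parts. The term containing $\nabla\chi_j$ is supported in a shell of thickness $2^{-j}$, and Schur's test gives the factor $2^{(k-j)/2}$. Since $\alpha<1$, we get $c_k(\nabla w_0)+c_k(w_1)\lesssim d_k$. In the same way $(\nabla w_0,w_1)$ is $O(\eps)$ in $\dot H^{1/2}$.

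Let $|x|<\rho$, and choose $j\ge j_0$ with $2^{-j}\sim\rho-|x|$. Then $w_0(x)=P_{\le j}v(x)+O(\eps)$. Take a ball of radius $2^{-j}$ in $\{|x'|>\rho\}$ at distance $O(2^{-j})$ from $x$. On this ball $P_{\le j}v$ is within $O(\eps)$ of $P_{\le j}v(x)$, and $|v-P_{\le j}v|$ has average $O(\eps)$. So $w_0$ is within $O(\eps)$ of $N$.

Let $u_0$ be the nearest point projection of $w_0$ to $N$, and let $u_1=\Pi(u_0)w_1$. By Lemma \ref{product}(b), these data obey the same bounds as $(w_0,w_1)$.

\emph{The solution.} Project $P_{\le j}(u_0,u_1)$ to $TN$ in the same way. This gives smooth data of norm $O(\eps)$, converging to $(u_0,u_1)$ in $H^1_{\rm loc}\times L^2_{\rm loc}$. Let $u^j$ be the corresponding smooth local solutions. By continuity and Proposition \ref{small}, they have $S\lesssim\eps$ and $c_k\le C_j2^{-4k}$ for $k\ge0$. So they are global, and their connections $A$ are Lipschitz. Let $\tilde u$ be a limit of the $u^j$. The envelope bound follows from Proposition \ref{small}.

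\emph{Agreement with $v$.} Fix $u=u^j$, with covariant derivative $D=\partial+A$. We first show that energy solutions $w$ with compact spatial support obey
\begin{equation}\label{covstr}
\|w\|_{L^4L^4}\lesssim\|w(0)\|_{\dot H^{1/2}}+\|D_tw(0)\|_{\dot H^{-1/2}}+\|D^\mu D_\mu w\|_{L^{4/3}L^{4/3}}.
\end{equation}
Put $\|f\|_{X^s}^2=\sum4^{sk}\|f_k\|_\cV^2$. The proof of Proposition \ref{error} applies with $f$ in place of $\Psi$. Together with \eqref{kato}, it gives
\[
\Big|\int\la A_\mu f,g\ra\,dt\Big|\lesssim\eps^2\|f\|_{X^{1/2}}\|g\|_{X^{-1/2}}.
\]
With $\pi=D_tw$ we have $\partial_tw=\pi-A_0w$ and
\[
\partial_t\pi=\Delta w+\partial_i(A_iw)+A_i\partial_iw-A_0\pi+A_iA_iw-D^\mu D_\mu w.
\]
Estimate the half-waves $w\pm i|\nabla|^{-1}\pi$ in $X^{1/2}$ by (V3). The terms linear in $A$ are absorbed by the trilinear bound above. The last two terms are placed in $L^{4/3}L^{4/3}$, using \eqref{Abound} and $X^{1/2}\subset L^4L^4$. This proves \eqref{covstr}.

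Now take $w=U^T\Pi(u)(v-u)$. The function $(p,p')\mapsto\Pi(p)(p'-p)$ agrees with $\exp_p^{-1}p'$ up to cubic errors. So its symmetrized covariant Hessian vanishes on the diagonal of $N\times N$. Choose a smooth $\zeta\ge0$ on $N\times N$, vanishing near the diagonal, such that $|w|+\zeta(u,v)\sim|v-u|$. Since $(u,v)$ is a wave map into $N\times N$, the chain rule gives
\[
|D^\mu D_\mu w|+|\Box\zeta(u,v)|\lesssim|v-u|\,(|\partial u|^2+|\partial v|^2).
\]
Apply \eqref{covstr}, its flat version, and finite speed of propagation, on a cone whose base is a ball in $\{|x|>\rho\}$. Since $\partial u$ and $\partial v$ are bounded in $L^4L^4$, Gronwall's inequality bounds $\|v-u^j\|_{L^4}$ on the cone by the local norms of the data of $w$ and $\zeta$. These tend to zero as $j\to\infty$.
\end{proof}

\section{Parallel transport along light cones}\label{cone-sec}

The low frequencies of the potential can rotate a dispersed wave by a large amount. We now show that they do not change its size.

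\begin{lemma}\label{transport}
Fix $k$ and a free wave $\Phi^0$ with data in $C_c^\infty$. Let $L$ be large, and suppose that $S([t_1,-L])\le\Lambda_1$. Then there is a function $W:S^2\to O(m)$ such that
\[
|\la\Psi_k(t_1),W(x/|x|)\Phi^0(t_1)\ra-\la\Psi_k(-L),\Phi^0(-L)\ra|\le CL^{-1/30},
\]
where $C$ depends only on $M,\Lambda_1,k,\Phi^0$.
\end{lemma}

\begin{proof}
Write $\Phi^0=(\partial_t+\Gamma)\phi$, where $\Box\phi=0$ and $\phi(0)=0$. For $t\le-L$, the function $\phi$ is supported in a shell $\Sigma_t=\{||x|+t|\le C\}$. It is $O(|t|^{-1})$ together with its derivatives. Its angular gradient and $(\partial_t-\partial_r)\phi$ are $O(|t|^{-2})$.

Let $2^{\kappa(t)}=|t|^{-0.9}$. In this proof put $a=A^{\kappa(t)}$ and $D=\partial+a$. By \eqref{abound}, $|\nabla^ja|\lesssim|t|^{-0.9(j+1)}$ and $|\partial_ta|\lesssim|t|^{-1.8}$. Define $W(t,\omega)$ by transport along the rays of the cone:
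\[
\partial_tW=-(a_0-\omega_ja_j)(t,-t\omega)\,W,\qquad W(-L,\omega)=1.
\]
Then $W$ is orthogonal. Differentiating in $\omega$ gives $|\nabla^j_\omega W|\lesssim|t|^{0.2j}$ for $j=1,2$. Setting $\omega=x/|x|$, we have on $\Sigma_t$
\[
|DW|\lesssim|t|^{-0.8},\qquad|D^\mu D_\mu W|\lesssim|t|^{-1.6},\qquad|(D_t-D_r)W|\lesssim|t|^{-1.8}.
\]
Let $\Phi=(D_t+\sigma\cdot D)(W\phi)$. The operator $(D_t-\sigma\cdot D)(D_t+\sigma\cdot D)$ equals $-D^\mu D_\mu$ up to curvature terms of size $|t|^{-1.8}$. Therefore
\[
\|\Phi-W\Phi^0\|_2\lesssim|t|^{-0.8},\qquad\|(D_t-\sigma\cdot D)\Phi\|_2\lesssim|t|^{-1.6}.
\]
By \eqref{para},
\[
\frac d{dt}\la\Psi_k,\Phi\ra=\la(\cA^k-\cA^{\kappa(t)})\Psi_k,\Phi\ra+\la E_k,\Phi\ra+O(|t|^{-1.6}).
\]
The second term integrates to $O(L^{-1/3})$, because $\|\Phi(t)\|_6\lesssim|t|^{-2/3}$. By Cauchy--Schwarz, \eqref{kato} and Lemma \ref{duhamel}, the integral of the first is bounded by a constant times the square root of
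\[
\int_{t_1}^{-L}|t|^{-2}\int_{\kappa(t)}^k\int_{\Sigma_t}|a_l|\,dx\,dl\,dt.
\]
If $f$ has frequency $O(2^l)$ with $l\ge\kappa(t)$, then $\|f\|_{L^r(\Sigma_t)}\lesssim2^{l/r}\|f\|_r$. Place $\dot R_l$ in $L^2$ and $\partial R_l$ in $L^3$. The innermost integral is then $O(|\Sigma_t|^{1/6}2^{-2l/3})$. So the whole expression is at most $C\int_L^\infty t^{-2+1/3+0.6}\,dt\lesssim L^{-1/15}$.
\end{proof}

\begin{lemma}\label{decouple}
Let $u^j$ have norm at most $M'+o(1)$, with $M'<M$. Consider finitely many sequences of bubbles, all in time intervals on which $S$ is bounded. The constants below depend only on $M$.

{\rm(a)} The number of pairwise divergent sequences of $\beta$-bubbles is $O(\beta^{-2})$.

{\rm(b)} Suppose that $u^j\to v$, and that some sequence of $\beta$-bubbles diverges from $(0,0,0)$. If the fixed time $s$ also lies in these intervals, then $\|\partial v(s)\|^2_{\dot H^{1/2}}\le M'^2-c\beta^2$.
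\end{lemma}

\begin{proof}
Write $\mathbf v(f)=(2^{k/2}f_k)_k\in\ell^2L^2$. Take a sequence of $\beta$-bubbles and a sequence of times $s_j$, and rescale at the bubbles. We claim that along a subsequence there are unit vectors $\Theta^j\in\ell^2L^2$ with
\begin{equation}\label{theta}
|\la\mathbf v(\Psi^j(s_j)),\Theta^j\ra|\ge c\beta,\qquad|\Theta_k^j(x)|\le C'\la s_j\ra^{-1}1_{|k|\le C'}1_{||x|-|s_j||\le C'}.
\end{equation}
Here $c$ depends only on $M$, while $C'$ may depend on the sequence.

Pass to a limiting solution, with spinor $\Psi$. It has a $\beta$-bubble, so $\|\Psi(t)\|_{\dot H^{1/2}}\gtrsim\beta$ at all times by Proposition \ref{small}. If $s_j\to s\in\R$, take for $\Theta^j$ a normalized, bounded, compactly supported approximation to $\mathbf v(\Psi(s))$.

If $s_j\to-\infty$, then $S((-\infty,0])<\infty$ in the limit. So $e^{-t\Gamma}\Psi(t)$ converges in $\dot H^{1/2}$ as $t\to-\infty$. Hence there are finitely many free waves $\Phi^0_k$, with $C_c^\infty$ data and total norm $1$, whose pairing with $\mathbf v(\Psi(-L))$ is $\gtrsim\beta$ for all large $L$. Fix $L$ large, and apply Lemma \ref{transport} to $u^j$ on $[s_j,-L]$. This gives \eqref{theta}. The case $s_j\to+\infty$ is symmetric.

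(a) Take $s_j$ to be the earliest of the bubble times. By Bessel's inequality it suffices to show that divergent bubbles give asymptotically orthogonal vectors. This is clear if their frequencies diverge. Otherwise, in rescaled variables, the vectors live on shells of radii $T,T'$ and bounded thickness, with centres at distance $d$, and $d+|T-T'|\to\infty$. If $d$ is bounded, the shells are eventually disjoint. If $d\to\infty$, their intersection has volume $O(\la T\ra\la T'\ra/d)$, which suffices.

(b) Take $s_j=s$. In the original variables $\Theta^j\rightharpoonup0$, by divergence and \eqref{theta}. The functions $(U^j)^T\partial v(s)$ are precompact in $\dot H^{1/2}$. To see this, approximate $\partial v(s)$ by test functions, and use Lemma \ref{product}(a) and Rellich's theorem. Hence \eqref{theta} forces $\|\partial u^j(s)-\partial v(s)\|_{\dot H^{1/2}}\gtrsim\beta$. Since $\partial u^j(s)\rightharpoonup\partial v(s)$, the claim follows.
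\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Pass to a subsequence along which any two of the sequences $Z_i$ either diverge or stay a bounded distance apart. By Lemma \ref{decouple}(a), they fall into finitely many classes. Rescale at a member of an infinite class, and pass to a limit $v$ on the union of the limiting intervals.

We have $|\partial q_k|\lesssim4^k$ and $\lambda_i|J_i|\ge\eta$. So each bubble in the class contributes a fixed positive amount to $\int_{J_i}\sum_k2^{-k/2}\|q_k\|_6^3\,dt$, and continues to do so in the limit. Thus $v$ has $S=\infty$, and its norm is exactly $M_c$.

By Lemma \ref{decouple}(b), no sequence of $\beta$-bubbles with times in a fixed $J_i$ can diverge from this class. In particular there is only one class, and we may rescale at $Z_0$. The intervals converge because $J_i\subset[t_{i-1},t_{i+1}]$.
\end{proof}

\section{The core of a critical solution}\label{core-sec}

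By Proposition \ref{compact}, any sequence of critical solutions, each rescaled at a bubble of its chain, has a critical limit. In particular,
\[
\lambda_{i+1}\sim\lambda_i,\qquad|J_i|\sim\lambda_i^{-1},\qquad|x_{i+1}-x_i|\lesssim\lambda_i^{-1}.
\]
We put $x(t)=x_i$ for $t\in J_i$, making either choice at a common endpoint.

\begin{lemma}\label{tight}
Uniformly over critical solutions and over $i$,
\[
\lim_{K\to\infty}\sup_{t\in J_i}\mathcal T(t;x_i,K/\lambda_i)=0,\qquad\lim_{n\to\infty}\sum_{k>k_i+n}(c_k^2+z_k^2+y_k^2)=0,
\]
where the norms in the second limit are taken on $J_i$.
\end{lemma}

\begin{proof}
It suffices to consider $i=0$ and a sequence $v^j\to v$ rescaled at $Z_0$, with $K_j,n_j\to\infty$. Let $\delta>0$. Since $v$ has norm $M_c$, there is a time $s$ with $\|\partial v(s)\|_{\dot H^{1/2}}^2>M_c^2-\delta^2$. By weak convergence, $\|\partial v^j(s)-\partial v(s)\|_{\dot H^{1/2}}\le\delta$ for large $j$.

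Hence $\mathcal T(s;0,\rho)\lesssim\delta$ for $v^j$, with $\rho$ independent of $j$. By Proposition \ref{fill}, on $J_0$ the function $\partial v^j$ is the sum of a function of norm $O(\delta)$ and a bounded element of $\dot H^{1/2}$ supported in a fixed ball. By Bernstein's inequality and \eqref{pseudo}, the latter contributes $O(\min(4^k,(2^kK_j)^{-10}))$ to $c_k(t;0,K_j)$. This tends to zero in $\ell^2$, which proves the first limit.

Now work on a fixed finite union of chain intervals containing $J_0$ and $s$. By the last part of Proposition \ref{compact}, $2^{-k}\|q_k\|_{L^\infty L^\infty}\to0$ as $k\to\infty$, uniformly in $j$. So $e_k\to0$ uniformly, by Lemma \ref{null}. Since $e$ is bounded in $\ell^1$, its high frequency tails tend to zero in $\ell^2$. By \eqref{almost} and Lemma \ref{product}(a),
\[
\sum_{k>n_j}c_k(\Psi)^2\lesssim\delta^2+o(1),
\]
with a constant independent of $\delta$. As $\delta$ is arbitrary, Lemmas \ref{duhamel} and \ref{product}(a), applied on $J_0$, give the second limit.
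\end{proof}

Combining this with Proposition \ref{fill}, we find for each $\eps>0$ a $K$ such that
\begin{equation}\label{outside}
\|q(t)\|_{L^3(|x-x_i|>K/\lambda_i+|t-t_i|)}\le\eps\quad\text{for all }t\text{ and }i.
\end{equation}
A bubble carries a fixed amount of $L^3$ norm within distance $O(1/\lambda_i)$ of its centre. Therefore
\begin{equation}\label{speed}
|x_i-x_{i'}|\le|t_i-t_{i'}|+C_2/\lambda_i+C_2/\lambda_{i'}.
\end{equation}

\begin{lemma}\label{eternal}
Every critical solution is defined for all $t\in\R$. Among the limits of its rescalings there is one with $\lambda_i\ge1$ for all $i$.
\end{lemma}

\begin{proof}
At a finite endpoint of the lifespan we would have $\lambda_i\to\infty$. Then $q(t_i)\to0$ in $L^2_{\rm loc}$, by \eqref{outside} and H\"older's inequality. By \eqref{energy} this forces $q=0$, which is absurd. So $\sum\lambda_i^{-1}$ diverges in both directions.

Let $\delta>0$. We claim that $\lambda_i^{-1}e^{-\delta|i|}$ is bounded. If not, rescale at indices where it sets a new record. The limit has $\sum\lambda_i^{-1}<\infty$ in one direction, a contradiction. Since $\delta$ is arbitrary, $\lambda_i^{-1}e^{-\delta|i|}$ attains its maximum. Rescale at a maximizing index and let $\delta\to0$.
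\end{proof}

\begin{proposition}\label{sub}
If a critical solution has $\lambda_i\ge1$ for all $i$, then there are $\delta_0,L_0>0$ such that $|x(t)-x(t')|\le(1-\delta_0)|t-t'|$ whenever $|t-t'|\ge L_0$.
\end{proposition}

\begin{proof}
Suppose not. Then there are unit vectors $\omega$ and intervals of length $L\to\infty$ across which $t-\omega\cdot x(t)$ increases by at most $o(L)$. Put
\[
\tau_i=t_i-\omega\cdot x_i,\qquad\tau(t)=\inf_{t_i\ge t}(\tau_i+C_2/\lambda_i).
\]
The function $\tau$ is nondecreasing, and $|\tau(t_i)-\tau_i|\le C_2/\lambda_i$ by \eqref{speed}. By the Hardy--Littlewood maximal inequality, there is a time $t$ with $\tau(t+h)-\tau(t-h)\le o(1)h$ for all $0<h\le L/4$. Rescale at the bubble of the interval containing $t$, and pass to the limit. We obtain a critical solution, a direction $\omega$ and a number $\tau_*$ with
\begin{equation}\label{luminal}
|t_i-\omega\cdot x_i-\tau_*|\le C_2/\lambda_i\quad\text{for all }i.
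\end{equation}
This property survives further limits. So by Lemma \ref{eternal} we may again assume that $\lambda_i\ge1$.

Suppose that $\lambda_i$ is unbounded in both directions. Let $i\to+\infty$ with $\lambda_i\to\infty$ in \eqref{outside}. By \eqref{luminal}, this shows that $q=0$ where $t-\omega\cdot x>\tau_*$. Letting $i\to-\infty$ shows that $q=0$ where $t-\omega\cdot x<\tau_*$. This is impossible.

So we may assume that $\lambda_i\sim1$ for $i\ge0$, the case $i\le0$ being symmetric. Multiply \eqref{energy} by $\arctan(t-\omega\cdot x)$ and by a spacetime cutoff at scale $L$. Using \eqref{outside}, we get
\[
\iint_{|t|+|x|\le L}\frac{|p(\omega)q|^2}{\la t-\omega\cdot x\ra^2}\,dx\,dt\lesssim\sup_t\int_{|x|\le2L}|q|^2\,dx=o(L).
\]
On the other hand, there are $K,c>0$ such that $\iint|p(\omega)q|^2\ge c$ on $\{|t-t_i|\le1,\ |x-x_i|\le K\}$ for each $i\ge0$. Otherwise some limit would have $p(\omega)q=0$ on a slab containing a bubble. There the map would depend only on $t-\omega\cdot x$, so $q\in L^3$ would vanish. By \eqref{luminal}, the left side above is therefore $\gtrsim L$, a contradiction.
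\end{proof}

\section{Decay and regularity}\label{decay-sec}

From now on $v$ is a critical solution with $\lambda_i\ge1$. Constants may depend on $v$.

\begin{proposition}\label{decay}
We have $|\partial^jv(t,x)|\lesssim\la x-x(t)\ra^{-j-\alpha}$ for $j=1,2,3$.
\end{proposition}

Put $c_k(K)=\sup_tc_k(t;x(t),K)$ for $K\ge0$. For $\nu\in\{\alpha,4\}$ and $0<\gamma\le1$, define
\begin{gather*}
w_k(K)=2^{\alpha k}\la2^k\la K\ra\ra^{-\nu},\qquad L=\sup_{k,K}\frac{c_k(K)}{w_k(K)+\gamma}<\infty,\\
d_k(K)=L(w_k(K)+\gamma).
\end{gather*}
For each $K$ the sequence $d_k(K)$ is an envelope. Our aim is to bound $L$ uniformly in $\gamma$. The first step shows that there are no waves far from the core.

\begin{lemma}\label{exterior}
For each $\theta>0$ there is $K_\theta$, independent of $\gamma$, such that $c_k(K)\le\theta d_k(K)$ whenever $K\ge K_\theta\max(1,2^{-k})$.
\end{lemma}

\begin{proof}
We use the translation representation of Lax and Phillips \cite{LP}. It provides a self-adjoint operator $\fs$ on $L^2$, given on the Fourier side away from $\xi=0$ by $-i(\sigma\cdot\xi)|\xi|^{-2}\partial_{|\xi|}|\xi|$, such that
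\begin{equation}\label{rad}
\lim_{t\to\pm\infty}\big\|f(\pm(|x|-|t|))\,e^{t\Gamma}\phi\big\|_2=\|f(\fs)\phi\|_2
\end{equation}
for bounded continuous $f$. On a ray through $x$ with velocity $\omega$, its symbol is $x\cdot\omega$.

By translation, consider the time $t=0$, with $x(0)=0$. Write $\approx$ for equality in $L^2$ up to $o(1)2^{-k/2}d_k(K)$, where $o(1)\to0$ as $\min(K,2^kK)\to\infty$. Since $d_k(0)\lesssim(2^kK)^4d_k(K)$, errors coming from \eqref{pseudo} at distances comparable to $K$ are $\approx0$. For the same reason it suffices to prove that $q_k(0)\approx0$ on $|x|\ge K/2$.

Put $T=K/20$ and $\rho=\delta_0T/10$. Apply Proposition \ref{fill} with radius $\rho$, once at $(0,0)$ and once at $(T,x(T))$. This gives solutions $u'$ and $u''$. They have norm $o(1)$ by Lemma \ref{tight}, and they lie under the envelope $Cd(\rho)$, where $d_k(\rho)\lesssim d_k(K)$. By \eqref{nearfree} there are $\phi',\phi''$ at frequency $2^k$ such that, for all $t$,
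\[
U'^Tq'_k\approx e^{t\Gamma}\phi',\qquad U''^Tq''_k\approx e^{t\Gamma}\phi''.
\]

At time $T$, both maps equal $v$ on $|x|>K/10$. There $|\nabla(U'^TU'')|\lesssim|A'|+|A''|$. By \eqref{Abound}, $U'^TU''$ is uniformly within $o(1)$ of a constant orthogonal matrix on this region. Changing $U''$ by a constant, we may take that matrix to be $1$. By \eqref{pseudo}, $e^{T\Gamma}\phi'\approx e^{T\Gamma}\phi''$ on $|x|\ge K/4$. Let $\zeta$ be smooth at scale $K$, equal to $1$ for $|x|\ge K/2$ and to $0$ for $|x|\le K/3$. Finite speed of propagation gives
\begin{equation}\label{match}
\zeta\phi'\approx\zeta\phi''.
\end{equation}

Let $t\to-\infty$. On $|x|>|t|+\rho$ we have $q'=q$. By Proposition \ref{sub}, this region is at distance at least $\delta_0|t|$ from $x(t)$. By Lemma \ref{tight} and Proposition \ref{fill}, $q$ agrees there with a function tending to zero in $\dot H^{1/2}$. So \eqref{pseudo} shows that in the limit $e^{t\Gamma}\phi'\approx0$ on $|x|\ge|t|+2\rho$. In the same way, as $t\to+\infty$ we have $e^{t\Gamma}\phi''\approx0$ on $|x-x(T)|\ge t-T+2\rho$. This set contains $\{|x|\ge t-8\rho\}$, because $|x(T)|\le T-10\rho$.

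Let $f$ be smooth at scale $\rho$, equal to $1$ for $s\le-7\rho$ and to $0$ for $s\ge-3\rho$. By \eqref{rad},
\begin{equation}\label{norad}
f(\fs)\phi'\approx0,\qquad(1-f(\fs))\phi''\approx0.
\end{equation}
On functions of frequency $2^k$, multiplication by $\zeta$ agrees with $G=1-\tilde P_k(1-\zeta)\tilde P_k$ up to $O((2^kK)^{-1})$. The operator $\fs$ is a sum of Fourier multipliers of degree $0$ composed with the $x_j$, and a multiplier of degree $-1$. Since $|x||\nabla\zeta|\lesssim1$, the kernel bound behind \eqref{comm} gives $\|[\fs,G]\|\lesssim2^{-k}$. Hence
\[
\|[f(\fs),G]\|\lesssim\|\widehat{f'}\|_1\|[\fs,G]\|\lesssim(2^k\rho)^{-1}.
\]
By \eqref{match} and \eqref{norad},
\[
\zeta\phi'\approx f(\fs)G\phi'+(1-f(\fs))G\phi''\approx0.
\]
Finally $q_k(0)\approx q'_k(0)\approx U'\phi'$ on $|x|\ge K/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Suppose that $L\to\infty$ along a sequence of values of $\gamma$. Choose $k,K,t$ with $c_k(t;x(t),K)\ge\frac12d_k(K)$, and translate so that $t=0$ and $x(0)=0$. By Lemma \ref{exterior}, $K\lesssim\max(1,2^{-k})$, so $d_k(K)\sim d_k(0)$. Put $b=2^{-k/2}d_k(0)$. Then
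\begin{equation}\label{stuck}
\begin{gathered}
\|q_k(0)\|_2\gtrsim b,\qquad\|q_k(t)\|_2\le b,\\
\|q_k(t)\|_{L^2(|x-x(t)|>K_\theta\max(1,2^{-k}))}\le\theta b
\end{gathered}
\end{equation}
for all $t$ and $\theta$. Since $c_k\lesssim1$, we must have $w_k(0)\to0$. So along a subsequence either $k\to-\infty$, or $\nu=4$ and $k\to+\infty$.

\emph{Low frequencies.} Let $k\to-\infty$. We have $|(\partial_t-\Gamma)q|\lesssim|P_{\le k}q|^2+|q-P_{\le k}q|^2$. Place the first term in $L^2$ and the second in $L^1$. This gives
\[
2^{-k/2}\|(\partial_t-\Gamma)q_k\|_2\lesssim\Big(\sum_{l\le k}2^{(l-k)/4}c_l(0)\Big)^2+\sum_{l>k}2^{k-l}c_l(0)^2.
\]
By Lemma \ref{tight}, $c_l(0)\lesssim c_l(2^{-l})\to0$ as $l\to-\infty$. Also $c_l(0)\lesssim2^{\alpha(l-k)_+}d_k(0)$. So the right side is $o(d_k(0))$. Thus for any fixed $T$, $q_k$ is within $o(b)$ of a free wave on $[0,2^{-k}T]$.

Fix $\theta$ small. By \eqref{stuck}, this free wave has $L^6$ norm $\gtrsim2^kb/K_\theta$ throughout the interval. For large $T$ this contradicts \eqref{str}.

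This bounds $L$ when $\nu=\alpha$. Hence $c_k(0)\lesssim\min(1,2^{\alpha k})$. So the energy is finite, and it is conserved by \eqref{energy}. If $\lambda_i\to\infty$ along a subsequence, then $c_k(q(t_i))\to0$ for each $k$ by Lemma \ref{tight}, and the energy would vanish. Therefore $\lambda_i\sim1$.

\emph{High frequencies.} Let $\nu=4$ and $k\to+\infty$. We choose $\theta$ small, then $T$ large, then $k_*$ large, all independently of $k$. We work on $[0,T]$. Since $\lambda_i\sim1$, Lemma \ref{tight} shows that $\bar c_k,\bar z_k\to0$ and that $\sum_{l\ge k_*}\bar y_l^2$ is as small as we wish.

By \eqref{transfer}, the bounds \eqref{stuck} hold for $\phi=\Psi_k$ up to $o(b)$. By Proposition \ref{error} and Lemma \ref{duhamel}, $e_k=o(d_k(0))$ and $\|\phi\|_\cV\le C_Tb$. So \eqref{almost} gives $\|\phi(t)\|_2\gtrsim b$ on $[0,T]$.

Let $\ell=x(T)/T$, so that $|\ell|\le1-\delta_0$. With $D=\partial+A^{k_*}$, put
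\[
X=(x-\ell t)\,\chi\Big(\frac{x-\ell t}{10T}\Big),\qquad\mathfrak m=4^{-k}(X\cdot D)(\sigma\cdot D).
\]
We compute $\frac d{dt}\la\mathfrak m\phi,\phi\ra$ from
\[
(D_t-\sigma\cdot D)\phi=(\cA^k-\cA^{k_*})\phi+E_k.
\]
By \eqref{kato} and \eqref{str}, the right side contributes at most $b^2$ after integration in time, once $k_*$ and $k$ are large. The commutator of $D_t-\sigma\cdot D$ with $\mathfrak m$ is
\[
4^{-k}(\partial_tX_j-\sigma\cdot\nabla X_j)\,\partial_j\Gamma,
\]
up to terms that are $O_{T,k_*}(2^{-k})$ on $\phi$. On $|x-x(t)|\le K_\theta$ this operator equals $-4^{-k}(\ell\cdot\nabla+\Gamma)\Gamma$, whose symbol is $\gtrsim\delta_0$ at frequency $2^k$. The complement of this ball contributes $O(\theta b^2)$ at each time. At times $0$ and $T$ we have $x(t)=\ell t$, so $|\la\mathfrak m\phi,\phi\ra|\lesssim(K_\theta+\theta T)b^2$. Altogether
\[
\delta_0T\lesssim1+K_\theta+\theta T,
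\]
which is false for small $\theta$ and large $T$.

So $L$ is bounded for $\nu=4$ as well, and $c_k(K)\lesssim2^{\alpha k}\la2^k\la K\ra\ra^{-4}$. By Bernstein's inequality, $|\nabla^jq_k(t,x)|\lesssim2^{(j+1)k}c_k(|x-x(t)|)$. Summing in $k$ for $j\le2$ gives the claim for spatial derivatives of $\partial v$. The remaining time derivatives come from \eqref{wm}.
\end{proof}

\section{Finishing the proof}\label{end-sec}

We first bring the core to rest, and then prove a Liouville theorem.

\begin{lemma}\label{rest}
After a Lorentz transformation, $|\partial^jv|\lesssim\la x\ra^{-j-\alpha}$ for $j=1,2,3$.
\end{lemma}

\begin{proof}
Let $\mathbf e=\frac12|\partial v|^2$ and $\mathbf p=-\partial_tv\cdot\nabla v$. Their integrals $E>0$ and $P$ are conserved, and $\partial_t\mathbf e+\operatorname{div}\mathbf p=0$. Translate so that $x(0)=0$. By Proposition \ref{decay},
\begin{equation}\label{mass}
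\frac d{dt}\int x\,\chi(x/K)\,\mathbf e\,dx=P+O(K^{-0.98})\quad\text{for }K\gg\la t\ra.
\end{equation}
The integral on the left is $Ex(t)+O(K^{0.02})$. Take $K\sim\la t\ra$, and note that the origin of time was arbitrary. We find that
\[
x(t)-x(t')=(t-t')P/E+O(\la t-t'\ra^{0.02}).
\]
By Proposition \ref{sub}, $|P/E|<1$, and $x(t)$ stays within bounded distance of a uniformly timelike curve. The distance to such a curve is comparable in any two Lorentz frames. So after a boost, Proposition \ref{decay} still holds, and now $|x(t)-x(t')|\lesssim\la t-t'\ra^{0.02}$.

Next we show that the tail of $\mathbf e$ is almost even. Normalize $x(0)=0$ again, and put $v^o(t,x)=v(t,x)-v(t,-x)$. Let $|x|=r$ be large. Mollify $v^o$ in space with a radial test function at scale $\rho=r^{2/3}$. This changes $\partial v^o(0,x)$ by $O(\rho r^{-2.99})$.

Apply Kirchhoff's formula from a time tending to $-\infty$. The boundary terms vanish by Proposition \ref{decay}. So the mollified derivative is
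\[
\int_{-\infty}^0\int\big(G(t,x-x')-G(t,x+x')\big)\,\Box v(t,x')\,dx'\,dt.
\]
Here $G$ is supported in $||x|+t|\le\rho$, and $\int|\nabla^jG(t,x)|\,dt\lesssim\rho^{-1-j}|x|^{-1}$. Also $|\Box v|\lesssim\la x'-x(t)\ra^{-3.98}$.

For $|x'|\le r/2$, only times $|t|\lesssim r$ occur, so $|x(t)|\lesssim r^{0.02}$. The mean value theorem bounds this part by
\[
\rho^{-2}r^{-1}\int_{|x'|\le r}|x'|\sup_{|t|\lesssim r}|\Box v(t,x')|\,dx'\lesssim\rho^{-2}r^{-0.92}.
\]
For $|x'|>r/2$ we have $|\Box v|\lesssim|x'|^{-3.98}$ at the relevant times, and this part is $O(\rho^{-1}r^{-1.98})$. Hence $|\partial v^o(0,x)|\lesssim r^{-9/4}$, and so
\[
|\mathbf e(0,x)-\mathbf e(0,-x)|\lesssim r^{-4.24}.
\]

The same holds about $x(t)$ at every time. So the integral in \eqref{mass} is $Ex(t)+O(1)$ as $K\to\infty$, uniformly in $t$. Thus $Ex(t)=tP+O(1)$. Since $x(t)=o(|t|)$, we get $P=0$, and $x(t)$ is bounded.
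\end{proof}

\begin{proposition}\label{liouville}
A wave map on $\R^{1+3}$ with $|\partial^jv|\lesssim\la x\ra^{-j-\alpha}$ for $j=1,2,3$ is constant.
\end{proposition}

\begin{proof}
Define the \emph{mean} of a bounded function of time as the limit of its averages over $[-T,T]$, along a fixed ultrafilter with $T\to\infty$. The derivative of a bounded function has mean zero, so we may integrate by parts in $t$ under the mean.

Write $x=r\omega$ with $r=e^s$. Let $\|f\|^2$ be the mean of $\int_{S^2}|f|^2\,d\omega$, which is a function of $s$. Put
\[
\|f\|_1^2=\|f\|^2+\|f_s\|^2+\|\nabla_\omega f\|^2+e^{2s}\|f_t\|^2.
\]
The functions below are locally equicontinuous in $s$, so the mean commutes with integration in $s$ over compact intervals.

Fix $t_0$, and let $w=v(t+t_0,x)-v(t,x)$ and $\psi=r^{1/2}w$. Then
\[
\mathcal P\psi:=\psi_{ss}+(\Delta_\omega-\tfrac14)\psi-e^{2s}\psi_{tt}=r^{5/2}\Box w.
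\]
The equation and the hypothesis give
\begin{equation}\label{ineq}
\|\mathcal P\psi\|\lesssim e^{-0.99s}\|\psi\|_1,\qquad\|\psi\|_1\lesssim e^{-1.49s}.
\end{equation}

\emph{A Carleman inequality.} Fix $s_0$. For $\tau\ge2$ put $h=\tau(s+e^{-(s-s_0)/2})$. On $s\ge s_0$ we have $h'\sim\tau$ and $h''=\frac\tau4e^{-(s-s_0)/2}$. We claim that if $f$ vanishes for $s\le s_0$ and $e^{\tau s}\|f\|_1\in L^2$, then
\begin{equation}\label{carleman}
\int h''e^{2h}\|f\|_1^2\,ds\lesssim\int e^{2h}\|\mathcal Pf\|^2\,ds.
\end{equation}
By a cutoff we may assume that $f$ has compact support in $s$. Put $g=e^hf$. The symmetric and antisymmetric parts of $e^h\mathcal Pe^{-h}$ are $\mathcal P_1=\mathcal P+h'^2$ and $\mathcal P_2=-2h'\partial_s-h''$. Integration by parts gives
\[
2\int\la\mathcal P_1g,\mathcal P_2g\ra\,ds=\int4h''\|g_s\|^2+(4h'^2h''-h'''')\|g\|^2+4h'e^{2s}\|g_t\|^2\,ds.
\]
Since $h''''=h''/4$, this controls every term in \eqref{carleman} except the angular one. That term is recovered from $\int\la\mathcal P_1g,h''g\ra\,ds$.

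\emph{Rapid decay.} Suppose that $e^{\tau s}\|\mathcal P\psi\|\in L^2(0,\infty)$ for some $\tau\ge2$. We claim that $e^{(\tau-1/4)s}\|\psi\|_1\in L^2(0,\infty)$. Let $\psi^\sharp$ be obtained from $\psi$ by projecting onto spherical harmonics of degree at most $n$, and applying the multiplier $1-\chi(i\partial_t/\kappa)$ in time. Then $\|\mathcal P\psi^\sharp\|\lesssim\|\mathcal P\psi\|$, uniformly in $n$ and $\kappa$. The function $\phi=r^{1/2}\psi^\sharp$ satisfies
\[
\phi_{rr}-\phi_{tt}=-r^{-2}\Delta_\omega\phi+r^{-3/2}\mathcal P\psi^\sharp,\qquad\|\phi\|+\|\Delta_\omega\phi\|\le C_{n,\kappa}\|\phi_t\|.
\]
Put $\mathcal E^2=\|\phi_r\|^2+\|\phi_t\|^2$. Then $\mathcal E\to0$ as $r\to\infty$, and
\[
|\partial_r\mathcal E|\le C_{n,\kappa}r^{-2}\mathcal E+Cr^{-3/2}\|\mathcal P\psi\|.
\]
Integrating from infinity and using the inequalities of Gronwall and Hardy, we get $r^\tau\mathcal E\in L^2((1,\infty),dr)$. That is, $e^{\tau s}\|\psi^\sharp\|_1\in L^2(0,\infty)$.

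So \eqref{carleman} applies to $\psi^\sharp$, cut off near $s=-1$, and it gives a bound independent of $n$ and $\kappa$. Now $w$ and $\partial w$ are time differences of bounded functions. Hence their parts of temporal frequency $O(\kappa)$ tend to zero uniformly as $\kappa\to0$. Letting $\kappa\to0$ and $n\to\infty$ proves the claim.

By \eqref{ineq}, the claim applies with $\tau=2.4$, and each application raises $\tau$ by $0.74$. So $e^{\tau s}\|\psi\|_1\in L^2(0,\infty)$ for every $\tau$.

\emph{Vanishing.} Apply \eqref{carleman} to $\psi$ times a cutoff which vanishes for $s\le s_0$ and equals $1$ for $s\ge s_0+1$. For large $\tau$, the part of the right side with $s\ge s_0+1$ is absorbed by \eqref{ineq}. What remains is $O(e^{2h(s_0+1)})$. Letting $\tau\to\infty$ shows that $\|\psi\|=0$ for $s>s_0+1$.

Since $s_0$ and $t_0$ are arbitrary and $\partial^2v$ is bounded, $\int|\partial_tv|^2\,dx$ has mean zero. Finally, the virial identity reads
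\[
\frac d{dt}\int\chi(x/K)\,x\cdot\mathbf p\,dx=\frac12\int\big(3|\partial_tv|^2-|\nabla v|^2\big)\,dx+O(K^{-0.98}).
\]
Take means and let $K\to\infty$. Then $\int|\nabla v|^2\,dx$ has mean zero as well. So the conserved energy vanishes, and $v$ is constant.
\end{proof}

A critical solution has a bubble, so it is not constant. Lemmas \ref{eternal} and \ref{rest} and Proposition \ref{liouville} therefore prove Proposition \ref{reduced}. This establishes Proposition \ref{main-prop}, and with it Theorem \ref{main}. \qed

\end{document}
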